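\documentclass[12pt]{article}

\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{\bf A grid construction for multicolour Ramsey graphs, and the order of $\log R_r(k)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When Ramsey graphs on the same colours are compounded by the usual product, their orders multiply, but so do their clique numbers. Applied to the superexponential triangle-free colourings found by OpenAI in 2026, that product gives $R_r(k)\ge r^{\Omega(r\log k)}$ for fixed $k$ and large $r$. The classical upper bound is $r^{(k-1)r}$.

This paper describes a construction in which the orders still multiply, while the clique numbers grow only additively. Copies of a triangle-free prototype are placed in a rectangular grid, with one set of colours for each row and one for each column. Cliques are limited by a random table in the row colours, and by a guessing rule in the column colours.

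As a result, there is an absolute constant $\delta>0$ such that $R_r(k)>(r/k^2)^{\delta kr}$ for all $r\ge2$ and $k\ge3$. Hence $R_r(k)=r^{\Theta(kr)}$, with absolute implied constants, for every fixed $k\ge 3$ as $r\to\infty$, and uniformly for $3\le k\le r^{0.49}$. In this range the Erd\H{o}s--Szekeres bound is therefore sharp up to a constant factor in the exponent. A corresponding result holds for non-diagonal Ramsey numbers.
\end{abstract}

\section{Introduction}

The subject of this paper is the growth of the classical Ramsey numbers when the number of colours is large.

Following Rowley \cite{Rowley}, we call a complete graph of order $N$, with its edges coloured from $1,\dots,r$, a \emph{$(k_1,\dots,k_r;N)$-graph} if it has no $K_{k_i}$ in colour $i$ for any $i$. The greatest order of such a \emph{Ramsey graph} is $R(k_1,\dots,k_r)-1$. In the \emph{diagonal} case, where every $k_i$ equals $k$, the Ramsey number is written $R_r(k)$.

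The argument of Erd\H{o}s and Szekeres \cite{ES}, as extended to many colours by Greenwood and Gleason \cite{GG}, bounds the Ramsey number by a multinomial coefficient. It gives
\begin{equation}\label{eq:upper}
R(k_1,\dots,k_r)\le r^{\sum_i(k_i-1)},\qquad\text{and so}\qquad R_r(k)\le r^{(k-1)r}.
\end{equation}
Recent improvements such as \cite{Balister} do not change the order of this exponent.

For many years all lower bounds had the form $2^{O(kr)}$, so that a factor $\log r$ was missing from the exponent. For large $k$, the bound obtained from random graphs \cite{Erdos} and products \cite{Abbott72} was improved by Conlon and Ferber \cite{CF}, Wigderson \cite{Wigderson} and Sawin \cite{Sawin}, among others. Brada\v{c} \cite{Bradac} reached $\Omega(2^{(r-1)k/2})$ for fixed $r\ge3$. For small $k$, attention centred on the limiting growth rate $\Gamma(k)=\lim_{r\to\infty}R_r(k)^{1/r}$. By compounding linear prototypes through templates, Rowley \cite{Rowley} raised the lower bounds on $\Gamma(k)$ for several $k$, obtaining in particular $\Gamma(3)\ge3.273\dots$. Ageron et al.\ \cite{Ageron} later reached $3.280\dots$.

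In 2026, OpenAI \cite{OpenAI} showed that $\Gamma(3)$ is infinite, and more precisely that $R_r(3)\ge r^{(1/3-o(1))r}$. Steiner \cite{Steiner} adapted the construction to odd cycles. The question of how growth depends on the clique size now concerns the \emph{growth exponent}
\[
\theta(k)=\liminf_{r\to\infty}\frac{\ln R_r(k)}{r\ln r}.
\]
The known way to pass from triangles to larger cliques is the product behind Abbott's inequality $R_r(5)\ge(R_r(3)-1)^2+1$, found in \cite{Abbott65} and used in \cite{Rowley}. Each further factor doubles the clique number. This leaves
\begin{equation}\label{eq:old}
\tfrac13\lfloor\log_2(k-1)\rfloor\le\theta(k)\le k-1 .
\end{equation}
Since $R_r(3)\le r^{(1+o(1))r}$, no bound for triangles can give more than $\log_2 k$ by this route.

We show that the upper bound has the correct order. There is an absolute constant $\delta>0$ such that
\begin{equation}\label{eq:main}
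R_r(k)-1\ge\left(\frac{r}{k^2}\right)^{\delta kr}\qquad\text{for all } r\ge2,\ k\ge3,
\end{equation}
and moreover $\theta(k)\ge(k-4)/25$. The missing factor $\log r$ is thus present, multiplying the whole of $kr$, whenever $r\ge k^{2+\varepsilon}$.

Section 2 sets out notation. Section 3 describes the grid construction, which is the new part of the argument. Section 4 supplies it with prototypes, by a small modification of the construction in \cite{OpenAI}, and derives an explicit lower bound. In section 5 we deduce \eqref{eq:main} and its non-diagonal form, and compare the old and new growth exponents. Section 6 discusses what remains open.

\section{Definitions and Notation}

We write $[n]$ for $\{1,\dots,n\}$. The $p$th coordinate of a vector $z$ is $z_p$.

A \emph{clique} in a given colour is a set of vertices all of whose pairs have that colour. The \emph{clique number} of the colour is the greatest size of such a set.

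The \emph{product} of two edge-coloured complete graphs is obtained by replacing each vertex of the first by a copy of the second. If the two graphs use disjoint sets of colours, then each colour keeps its clique number, and the orders multiply.

The letter $h$ always denotes an integer with $h\ge3$. It determines two further integers,
\[
m=\lceil 2h\ln h\rceil\qquad\text{and}\qquad d=\lceil 2hm\ln h\rceil .
\]
Note that $m\le d$.

\section{The Grid Construction}

We first specify the prototypes. They are triangle-free colourings in which each edge has a choice of many colours, and each colour has small chromatic number. (Colourings with several colours on each edge are studied in \cite{SetCol}.) We then prepare two auxiliary objects, a guessing rule and a table, which depend only on numerical parameters. Finally we define the compound graph and bound its clique numbers, first in the column colours and then in the row colours.

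\begin{definition}\label{def:proto}
An \emph{$(n,s,h)$-prototype} consists of a finite non-empty set $X$, graphs $F_1,\dots,F_n$ on $X$, and \emph{labellings} $\ell_1,\dots,\ell_n:X\to[h]$, such that:
\begin{itemize}
\item[(P1)] each $F_c$ is triangle-free;
\item[(P2)] $\ell_c(x)\ne\ell_c(x')$ whenever $xx'$ is an edge of $F_c$;
\item[(P3)] every pair of distinct elements of $X$ is an edge of at least $s$ of the $F_c$.
\end{itemize}
Its \emph{order} is $|X|$.
\end{definition}

The first lemma is not new in substance. It is the hat-guessing strategy for complete bipartite graphs of Alon, Ben-Eliezer, Shangguan and Tamo \cite{ABST}, which is related to the zero-error list decoding of \cite{CRRS} and is also used in \cite{OpenAI}. We need alphabets of different sizes on the two sides.

\begin{lemma}\label{lem:guess}
Let $a\ge1$, $\Sigma=[h]^a$ and $s=ad$. There are maps $f:\Sigma^m\to[h]^s$ and $g:[h]^s\to\Sigma^m$ such that, for all $y\in\Sigma^m$ and $z\in[h]^s$,
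\[
z_p=f(y)_p\ \text{ for some }p\in[s],\qquad\text{or}\qquad y_p=g(z)_p\ \text{ for some }p\in[m].
\]
\end{lemma}

\begin{proof}
Choose the values of $f$ independently and uniformly at random. Say that $y$ \emph{misses} $z$ if $f(y)_p\ne z_p$ for every $p$. The expected number of pairs consisting of a vector $z$ and a set of $m+1$ vectors $y$, all missing $z$, is at most
\[
h^s\,h^{am(m+1)}\,(1-1/h)^{s(m+1)}\le h^s\,h^{am(m+1)}\,e^{-s(m+1)/h}.
\]
Since $m+1>2h\ln h$, we have $h^s<e^{s(m+1)/(2h)}$. Since $s\ge2ahm\ln h$, we have $h^{am(m+1)}\le e^{s(m+1)/(2h)}$. The expectation is therefore less than $1$, and we may fix $f$ so that each $z$ is missed by at most $m$ vectors.

For each $z$, list those vectors as $y^1,y^2,\dots$. Let $g(z)_p$ be the $p$th coordinate of $y^p$ if the list has a $p$th member, and let it be arbitrary otherwise. If the first alternative fails for $y$ and $z$, then $y=y^p$ for some $p\le m$, and so the second holds.
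\end{proof}

The table is a map $Z:[h]^b\times[h]^b\to[h]$. The next definition describes, recursively, the pattern that a clique in a row colour will produce in it.

\begin{definition}\label{def:level}
A non-empty set $S\subseteq[h]^b$ is \emph{level} for $Z$ if $|S|=1$, or if the following holds. In the first coordinate on which the members of $S$ do not all agree, they take exactly two values. The two resulting classes can be named $S_1$ and $S_2$ so that both are level and, for each $\tau\in S_2$, the entry $Z(\sigma,\tau)$ is the same for all $\sigma\in S_1$.
\end{definition}

\begin{lemma}\label{lem:table}
For every $b\ge1$ there is a table $Z$ with no level set of size $4b+1$.
\end{lemma}

\begin{proof}
Put $t=4b+1$, so that $\binom t2=2bt$. Choose the entries of $Z$ independently and uniformly at random.

Fix a set $S$ of size $t$. Split it by the first coordinate on which it is not constant, and continue in the same way within each class until only single elements remain. If some split produces more than two classes, then $S$ is not level. Otherwise there are exactly $t-1$ splits, determined by $S$, and there are $2^{t-1}$ ways to name the classes $(S_1,S_2)$ at all of them. Fix one such naming.

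Each unordered pair of members of $S$ is separated by exactly one split. The sets $S_1\times S_2$ belonging to different splits are therefore disjoint, and $\sum|S_1||S_2|=\binom t2$, where the sum is over all splits. The splits involving a given member of $S$ occur at strictly increasing coordinates, so there are at most $b$ of them, and $\sum|S_2|\le bt$. The probability that the condition on $Z$ in Definition \ref{def:level} holds at every split is
\[
h^{-\sum(|S_1|-1)|S_2|}\le h^{-\binom t2+bt}=h^{-bt}.
\]
There are at most $h^{bt}/t!$ choices of $S$. The expected number of level sets of size $t$ is thus at most $2^{t-1}/t!$, which is less than $1$.
\end{proof}

\begin{theorem}[Grid Construction Theorem]\label{thm:grid}
Let $a,b\ge1$, and suppose that there is an $(n,ad,h)$-prototype of order $N$. Then the edges of the complete graph of order $N^{ab}$ can be coloured with $an$ `row colours' and $bn$ `column colours' so that every row colour has clique number at most $4b$, and every column colour has clique number at most $a+1$.
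\end{theorem}

Informally, the vertices are $a\times b$ arrays, and an edge is offered to the colours of the row and the column in which its ends first differ. A row colour accepts only if an entry of the table takes a prescribed value, and this keeps its cliques small, much as in the random graphs of \cite{Erdos}. The prescribed values encode the column labels of one end of the edge. If every row colour refuses, the table entries reveal enough about those labels for some column colour to guess its own label exactly. The guess depends on the whole of the current row. This does no harm to a column colour, because two vertices of one of its cliques that agree up to a cell of that column also agree on the rest of that row.

\begin{proof}
Put $s=ad$. Take $f$ and $g$ from Lemma \ref{lem:guess}, and $Z$ from Lemma \ref{lem:table}. Fix a linear order on the vertex set $X$ of the prototype. For each pair $x<x'$ in $X$, use (P3) to fix a sequence $c_1,\dots,c_s$ of distinct indices such that $xx'$ is an edge of every $F_{c_p}$. We call it the \emph{sequence} of that pair.

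\medskip\noindent\emph{The colouring.}
The vertices are the $N^{ab}$ arrays $v=(v_{ij})$, with $i\in[a]$, $j\in[b]$ and entries in $X$. The cells are read row by row, in the order
\[
(1,1),\dots,(1,b),\ (2,1),\dots,(2,b),\ \dots,\ (a,b).
\]
There is a row colour $\mathrm{row}(i,c)$ for each $i\in[a]$ and $c\in[n]$, and a column colour $\mathrm{col}(j,c)$ for each $j\in[b]$ and $c\in[n]$. A vertex $v$ has \emph{row labels} and \emph{column labels}
\[
\lambda_{i,c}(v)=\bigl(\ell_c(v_{i1}),\dots,\ell_c(v_{ib})\bigr)\in[h]^b,\qquad
\mu_{j,c}(v)=\bigl(\ell_c(v_{1j}),\dots,\ell_c(v_{aj})\bigr)\in[h]^a .
\]

Given two distinct vertices, let $(i,j)$ be the first cell in which they differ, and name them $u$ and $v$ so that $u_{ij}<v_{ij}$. Let $c_1,\dots,c_s$ be the sequence of the pair $u_{ij}<v_{ij}$. Define $y\in\Sigma^m$ and $z\in[h]^s$ by
\begin{equation}\label{eq:yz}
y_p=\mu_{j,c_p}(v)\quad(p\in[m]),\qquad
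z_p=Z\bigl(\lambda_{i,c_p}(u),\lambda_{i,c_p}(v)\bigr)\quad(p\in[s]).
\end{equation}
If $z_p=f(y)_p$ for some $p\in[s]$, take the least such $p$ and give $uv$ the colour $\mathrm{row}(i,c_p)$. Otherwise Lemma \ref{lem:guess} provides a least $p\in[m]$ with $y_p=g(z)_p$, and we give $uv$ the colour $\mathrm{col}(j,c_p)$. Every edge is now coloured.

We note two consequences of the rule. If an edge has colour $\mathrm{row}(i,c)$ or $\mathrm{col}(j,c)$, then the first cell in which its ends differ lies in row $i$ or in column $j$ respectively. In either case the two entries in that cell are adjacent in $F_c$, and so have different labels under $\ell_c$.

\medskip\noindent\emph{Splitting a clique.}
Let $K$ be a clique, with $|K|\ge2$, in a colour $\mathrm{row}(i,c)$ or $\mathrm{col}(j,c)$. Its \emph{splitting cell} is the first cell in which its members do not all agree. Two members which differ in that cell differ there for the first time. Hence the distinct entries in the splitting cell are pairwise adjacent in $F_c$, and by (P1) there are exactly two of them, say $x<x'$.

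Let $K^-$ and $K^+$ be the sets of members with entries $x$ and $x'$ respectively. All edges $uv$ with $u\in K^-$ and $v\in K^+$ were coloured using the same cell and the same sequence $c_1,\dots,c_s$, with $u$ and $v$ in the roles they have in \eqref{eq:yz}. Since the terms of the sequence are distinct, these edges also used the same position $p$, namely the one with $c_p=c$.

\medskip\noindent\emph{The column colours.}
Let $K$ have colour $\mathrm{col}(j,c)$ and splitting cell $(i,j)$. We claim that $|K^+|=1$.

Suppose that $v$ and $v'$ are distinct members of $K^+$. They agree in all cells up to and including $(i,j)$. The first cell in which they differ is in column $j$, so it is $(i',j)$ for some $i'>i$. It follows that $v$ and $v'$ agree throughout row $i$, and so $\lambda_{i,c'}(v)=\lambda_{i,c'}(v')$ for every $c'\in[n]$.

Take any $u\in K^-$. By \eqref{eq:yz}, the edges $uv$ and $uv'$ have the same vector $z$. Both have colour $\mathrm{col}(j,c_p)$, and therefore
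\[
\mu_{j,c}(v)=g(z)_p=\mu_{j,c}(v').
\]
But the entries of $v$ and $v'$ in cell $(i',j)$ have different labels under $\ell_c$. This contradiction proves the claim.

Thus $K^-$ contains all but one of the members of $K$. If $|K^-|\ge2$, its splitting cell lies further down column $j$, and we may repeat the argument. The column has $a$ cells, so $|K|\le a+1$.

\medskip\noindent\emph{The row colours.}
Let $K$ be a non-empty clique in colour $\mathrm{row}(i,c)$, and write $\lambda$ for $\lambda_{i,c}$. Any two members of $K$ have entries with different $\ell_c$-labels in some cell of row $i$, so $\lambda$ is injective on $K$. We show by induction on $|K|$ that $\lambda(K)$ is level for $Z$. This is immediate when $|K|=1$.

Otherwise let $(i,j)$ be the splitting cell. The vectors in $\lambda(K)$ agree in their first $j-1$ coordinates. In coordinate $j$ they take exactly two values, $\ell_c(x)$ and $\ell_c(x')$. The two classes are $S_1=\lambda(K^-)$ and $S_2=\lambda(K^+)$, and both are level by induction. For $u\in K^-$ and $v\in K^+$, the colouring rule gives
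\[
Z\bigl(\lambda(u),\lambda(v)\bigr)=f(y)_p,\qquad\text{where}\quad
y=\bigl(\mu_{j,c_1}(v),\dots,\mu_{j,c_m}(v)\bigr).
\]
The right-hand side does not depend on the choice of $u$ in $K^-$. Hence $\lambda(K)$ is level.

A clique of size $4b+1$ would therefore give a level set of that size, contrary to the choice of $Z$. This completes the proof.
\end{proof}

When $a=b$, the compound graph has the order of a product of $a^2$ copies of the prototype, but uses only $2a$ sets of colours. Each colour serves in $a$ copies. Reusing it that often in the ordinary product could give a clique number of $2^a$, whereas here the clique number is at most $4a$.

\section{New Lower Bounds for $R_r(k)$}

To apply Theorem \ref{thm:grid} we need prototypes of large order. These are provided by the recursive construction of OpenAI \cite{OpenAI}, in which different blocks omit different colours and the edges between blocks are coloured by guessing labels. We index the blocks by a code, and repeat the guessing $s$ times for each pair of blocks in order to obtain (P3). The idea is otherwise that of \cite{OpenAI}, and a full proof is included for completeness.

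\begin{theorem}\label{thm:proto}
Let $s\ge1$ and $w\ge sd\ln h$ be integers. There is an $(hw,s,h)$-prototype of order at least $(h/15)^{hw}$.
\end{theorem}

\begin{proof}
Let $f:[h]^m\to[h]^d$ and $g:[h]^d\to[h]^m$ be given by Lemma \ref{lem:guess} with $a=1$. Put $D=sd$, so that $D\le w$.

For $j=1,\dots,h$ we build a $(jw,s,j)$-prototype $X_j$, with its graphs indexed by $[w]\times[j]$. Let $X_1$ be a single vertex, with no edges and all labels equal to $1$.

For $j\ge2$, choose a maximal set $\mathcal C\subseteq[j]^w$ in which any two words differ in at least $D$ positions. At most $\binom wDj^D\le2^wj^D$ words lie within distance $D$ of a given word, so
\[
|\mathcal C|\ge j^{w-D}2^{-w}.
\]
Let $X_j$ be the disjoint union of \emph{blocks} $B_P$, one for each $P\in\mathcal C$, each a copy of $X_{j-1}$. The $w$ indices $(i,P_i)$ are called \emph{absent} from $B_P$, and the other $(j-1)w$ indices are \emph{present}. Assign the graphs and labellings of the copy of $X_{j-1}$ bijectively to the present indices. For an absent index, put no edges inside $B_P$, and give every vertex of $B_P$ the label $j$.

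For each pair of distinct words, taken in a fixed order $P,Q$, choose $s$ disjoint sets of $d$ positions in which they differ. For each of these sets $\{i_1,\dots,i_d\}$ we do the following. Put
\[
\alpha_p=(i_p,Q_{i_p})\quad(p\in[d]),\qquad \beta_p=(i_p,P_{i_p})\quad(p\in[m]).
\]
Then $\alpha_p$ is present in $B_P$ and absent from $B_Q$, and the reverse is true of $\beta_p$. For $u\in B_P$ and $v\in B_Q$, let
\[
z(u)=\bigl(\ell_{\alpha_p}(u)\bigr)_{p\in[d]},\qquad y(v)=\bigl(\ell_{\beta_p}(v)\bigr)_{p\in[m]}.
\]
Add the edge $uv$ to $F_{\alpha_p}$ whenever $z(u)_p=f(y(v))_p$, and to $F_{\beta_p}$ whenever $y(v)_p=g(z(u))_p$.

For a given pair of blocks, the indices $\alpha_p$ and $\beta_p$ arising from the $s$ sets are all distinct. By Lemma \ref{lem:guess}, each set places $uv$ in at least one graph. This gives (P3) between blocks, and it holds within blocks by induction.

Now fix an index $c$. Every edge of $F_c$ between two blocks joins a block where $c$ is present to one where it is absent. Its ends therefore have a label less than $j$ and the label $j$ respectively, and (P2) follows.

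Suppose that $F_c$ contains a triangle. Two of its vertices lie in blocks of the same kind, as regards the presence of $c$. Being adjacent, they must lie in a single block $B$, in which $c$ is present. By induction the third vertex lies outside $B$, and so in a block from which $c$ is absent. The rule above then prescribes, as a function of that third vertex, a single value of $\ell_c$ for all its $F_c$-neighbours in $B$. This contradicts (P2), and so (P1) holds.

Finally, using $h!\ge(h/e)^h$ and $D\ln h\le w$, we have
\[
|X_h|\ge(h!)^{w-D}\,2^{-hw}\ge\left(\frac{h}{2e}\right)^{hw}h^{-hD}\ge\left(\frac{h}{2e^2}\right)^{hw},
\]
and $2e^2<15$.
\end{proof}

Combining the two theorems gives an explicit bound.

\begin{theorem}\label{thm:explicit}
Let $k\ge3$ and $h\ge30$, and put $\kappa=\max\{1,(k-4)/5\}$. If $r\ge25k^2(h\ln h)^5$, then
\[
R_r(k)-1\ge(h/30)^{\kappa r}.
\]
\end{theorem}

\begin{proof}
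Since $h\ln h>100$, we have $m\le2.01\,h\ln h$ and $d\le4.03\,(h\ln h)^2$. We shall also use the fact that, for integers $w\ge h$,
\begin{equation}\label{eq:round}
(h/15)^{w/(w+1)}\ge h/30,
\end{equation}
which holds because $h/15\le2^{w+1}$.

First let $w=\lfloor r/h\rfloor$, so that $w\ge d\ln h\ge h$ and $hw\ge rw/(w+1)$. Take the prototype of Theorem \ref{thm:proto} with $s=1$, and colour each edge with the index of one graph containing it. This colouring is triangle-free and uses at most $r$ colours. By \eqref{eq:round} its order is at least $(h/30)^r$. That settles the case $\kappa=1$.

Now let $k\ge10$, and put
\[
a=k-2,\qquad b=\left\lfloor\frac{k-1}{4}\right\rfloor,\qquad w=\left\lfloor\frac{r}{(a+b)h}\right\rfloor,\qquad n=hw .
\]
As $a+b\le5k/4$, we have
\[
w\ge20k\,h^4(\ln h)^5-1\ge17k\,h^4(\ln h)^5\ge ad^2\ln h .
\]
Theorem \ref{thm:proto}, with $s=ad$, therefore gives an $(n,ad,h)$-prototype of order at least $(h/15)^n$. Theorem \ref{thm:grid} turns it into a colouring of order at least $(h/15)^{abn}$, using $(a+b)n\le r$ colours. It has no monochromatic $K_k$, since both $4b$ and $a+1$ are at most $k-1$.

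We have $a\ge k-4$ and $b\ge(k-4)/4$, and hence $ab/(a+b)\ge(k-4)/5$. Also $(a+b)n\ge rw/(w+1)$. Thus
\[
abn\ge\frac{k-4}{5}\cdot r\cdot\frac{w}{w+1},
\]
and \eqref{eq:round} completes the proof.
\end{proof}

\section{Updated Growth Rates}

We can now prove the bound announced in the introduction.

\begin{theorem}\label{thm:main}
There is an absolute constant $\delta>0$ such that $R_r(k)-1\ge(r/k^2)^{\delta kr}$ for all $r\ge2$ and $k\ge3$. Consequently, for each $\varepsilon>0$ and all $k\ge3$ and $r\ge k^{2+\varepsilon}$,
\[
\frac{\delta\varepsilon}{2+\varepsilon}\,kr\ln r\le\ln R_r(k)\le kr\ln r .
\]
Furthermore, $\theta(k)\ge(k-4)/25$ for every $k\ge3$.
\end{theorem}

\begin{proof}
Put $x=r/k^2$. There is an absolute constant $x_0>2$ such that, for $x\ge x_0$, the integer $h=\lfloor x^{1/6}\rfloor$ satisfies $25(h\ln h)^5\le x$ and $h/30\ge x^{1/7}$. Since $\kappa\ge k/9$, Theorem \ref{thm:explicit} then gives $R_r(k)-1\ge x^{kr/63}$.

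For $x<x_0$ we use the classical bound. Erd\H{o}s \cite{Erdos} proved that $R_2(k)>2^{k/2}$ for $k\ge3$. A product of $\lfloor r/2\rfloor$ two-coloured graphs on disjoint pairs of colours therefore shows that
\[
R_r(k)-1\ge\lfloor2^{k/2}\rfloor^{\lfloor r/2\rfloor}\ge2^{kr/9}.
\]
The first assertion follows with $\delta=\min\{1/63,\,1/(9\log_2x_0)\}$.

If $r\ge k^{2+\varepsilon}$ then $x\ge r^{\varepsilon/(2+\varepsilon)}$. Together with \eqref{eq:upper}, this gives the second assertion. For the last, fix $k$ and take the largest $h$ allowed in Theorem \ref{thm:explicit}, which is $r^{1/5-o(1)}$ as $r\to\infty$.
\end{proof}

Table \ref{tab:exp} compares the new lower bound on $\theta(k)$ with the bounds in \eqref{eq:old}. The new one is the larger of the two lower bounds for all $k\ge46$. We have not tried to optimise the constant $1/25$.

\begin{table}[ht]
\begin{center}
\begin{tabular}{|l|c|c|c|c|c|}
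\hline
$k$ & 65 & 129 & 257 & 1025 & order in $k$\\
\hline
Lower bound in \eqref{eq:old} & $2$ & $7/3$ & $8/3$ & $10/3$ & $\log k$\\
Theorem \ref{thm:main} & $2.44$ & $5$ & $10.12$ & $40.84$ & $k$\\
Upper bound in \eqref{eq:old} & $64$ & $128$ & $256$ & $1024$ & $k$\\
\hline
\end{tabular}
\end{center}
\caption{\label{tab:exp}Bounds on the growth exponent $\theta(k)$.}
\end{table}

The non-diagonal case follows by grouping colours with similar clique sizes.

\begin{corollary}\label{cor:nondiag}
For all sufficiently large $r$, and all integers $k_1,\dots,k_r$ between $3$ and $r^{1/4}$,
\[
r^{(\delta/14)\sum_ik_i}\le R(k_1,\dots,k_r)\le r^{\sum_ik_i}.
\]
\end{corollary}

\begin{proof}
The upper bound follows from \eqref{eq:upper}. For the lower bound, assume that $k_1\ge\dots\ge k_r$, and put $q=\lfloor r^{2/3}\rfloor$. For $1\le j\le\lfloor r/q\rfloor$, we have $q/k_{jq}^2\ge r^{1/7}$ once $r$ is large. Theorem \ref{thm:main} then gives a graph of order at least $r^{\delta qk_{jq}/7}$, on the colours $(j-1)q+1,\dots,jq$, with no monochromatic clique of size $k_{jq}$.

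The product of these graphs is a Ramsey graph for $(k_1,\dots,k_r)$. Since $k_i\le k_{jq}$ for $i>jq$, and $qk_1\le r\le\frac13\sum_ik_i$, we have
\[
\sum_jq\,k_{jq}\ge\sum_{i>q}k_i\ge\tfrac12\sum_ik_i .
\]
The product therefore has the required order.
\end{proof}

\section{Some Conclusions}

The ordinary product offers two choices for each new factor: use new colours, or reuse old ones and multiply their clique numbers. The grid construction allows a colour to be reused at a constant additive cost, on average, for each use. In return it asks for a prototype with small labels and many colours available on each edge. With the prototypes of section 4, this determines $\log R_r(k)$ up to a constant factor whenever $r\ge k^{2+\varepsilon}$. Three questions are left open.

The first is the value of the constant. We now know that $\theta(k)/k$ is bounded above and below by positive constants, but not whether it tends to a limit, or whether that limit could be $1$.

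The second concerns the range of $k$. The grid has a number of rows and columns proportional to $k$. Each row also needs a number of colours at least proportional to $k$, in order to encode column labels having about $k$ coordinates. This is why the ratio $r/k^2$ appears. For $k\ge\sqrt r$ the construction gives nothing new, and in particular it does not decide whether $\log R_r(k)$ has order $kr\log r$ when $k$ tends to infinity much faster than $r$.

The third concerns linear graphs, in which the colour of an edge depends only on the difference of its ends. The graphs of \cite{Rowley} are linear, but those constructed here need not be: already in the prototypes, different blocks omit different colours. Whether linear Ramsey graphs, and the Schur numbers in particular, grow superexponentially in the number of colours is not settled by this work.

\begin{thebibliography}{99}

\bibitem{Abbott65} H.L.~Abbott, Some Problems in Combinatorial Analysis, \emph{Ph.D. Thesis}, University of Alberta, Edmonton (1965).

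\bibitem{Abbott72} H.L.~Abbott, A note on Ramsey's theorem, \emph{Canad. Math. Bull.} {\bf 15} (1972), 9--10.

\bibitem{Ageron} R.~Ageron, P.~Casteras, T.~Pellerin, Y.~Portella, A.~Rimmel and J.~Tomasik, New lower bounds for Schur and weak Schur numbers, arXiv:2112.03175.

\bibitem{ABST} N.~Alon, O.~Ben-Eliezer, C.~Shangguan and I.~Tamo, The hat guessing number of graphs, \emph{J. Combin. Theory Ser. B} {\bf 144} (2020), 119--149.

\bibitem{Balister} P.~Balister, B.~Bollob\'as, M.~Campos, S.~Griffiths, E.~Hurley, R.~Morris, J.~Sahasrabudhe and M.~Tiba, Upper bounds for multicolour Ramsey numbers, \emph{J. Amer. Math. Soc.} {\bf 39} (2026), 765--780.

\bibitem{Bradac} D.~Brada\v{c}, Off-diagonal Ramsey numbers, arXiv:2605.28793.

\bibitem{CRRS} S.~Chakraborty, J.~Radhakrishnan, N.~Raghunathan and P.~Sasatte, Zero error list-decoding capacity of the $q/(q-1)$ channel, \emph{Proc. FSTTCS} (2006), 129--138.

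\bibitem{CF} D.~Conlon and A.~Ferber, Lower bounds for multicolor Ramsey numbers, \emph{Adv. Math.} {\bf 378} (2021), 107528.

\bibitem{SetCol} D.~Conlon, J.~Fox, X.~He, D.~Mubayi, A.~Suk and J.~Verstra\"ete, Set-coloring Ramsey numbers via codes, arXiv:2206.11371.

\bibitem{Erdos} P.~Erd\H{o}s, Some remarks on the theory of graphs, \emph{Bull. Amer. Math. Soc.} {\bf 53} (1947), 292--294.

\bibitem{ES} P.~Erd\H{o}s and G.~Szekeres, A combinatorial problem in geometry, \emph{Compositio Math.} {\bf 2} (1935), 463--470.

\bibitem{GG} R.E.~Greenwood and A.M.~Gleason, Combinatorial relations and chromatic graphs, \emph{Canad. J. Math.} {\bf 7} (1955), 1--7.

\bibitem{OpenAI} OpenAI, Ten advances in mathematics and theoretical computer science (2026), \texttt{openai.com/index/ten-advances-in-mathematics}.

\bibitem{Rowley} F.~Rowley, A generalised linear Ramsey graph construction, arXiv:1912.01164.

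\bibitem{Sawin} W.~Sawin, An improved lower bound for multicolor Ramsey numbers and a problem of Erd\H{o}s, \emph{J. Combin. Theory Ser. A} {\bf 188} (2022), 105579.

\bibitem{Steiner} R.~Steiner, Multicolor Ramsey numbers of odd cycles are superexponential, arXiv:2608.02537.

\bibitem{Wigderson} Y.~Wigderson, An improved lower bound on multicolor Ramsey numbers, \emph{Proc. Amer. Math. Soc.} {\bf 149} (2021), 2371--2374.

\end{thebibliography}

\end{document}
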